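# Hamilton cycles in highly connected digraphs of bounded independence number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every strongly $C\alpha^{84}$-connected digraph with independence number at most $\alpha$ has a Hamilton cycle, where $C$ is an absolute constant. This is a directed analogue of the Chvátal–Erdős theorem, and it answers a question from the 1990 survey of Jackson and Ordaz. More generally, if the connectivity is at least a polynomial in $\alpha$ and $k$, then the vertices can be partitioned into $k$ paths with arbitrarily prescribed ends.

## 1 Introduction and main results

Chvátal and Erdős [6] proved that a graph with at least three vertices has a Hamilton cycle whenever its connectivity is at least its independence number. We study the corresponding question for digraphs. The *independence number* $\alpha(D)$ of a digraph $D$ is the largest size of a vertex set spanning no arc. We call $D$ *$\kappa$-connected* if it has more than $\kappa$ vertices and remains strongly connected whenever fewer than $\kappa$ vertices are deleted.

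Several classical results show that digraphs of small independence number are close to being Hamiltonian. Gallai and Milgram [11] proved that $V(D)$ can be partitioned into at most $\alpha(D)$ paths. A strongly connected digraph has a Hamilton cycle if $\alpha(D)=1$, by Camion's theorem [4], and a Hamilton path if $\alpha(D)=2$, by a theorem of Chen and Manalastas [5]. Bessy and Thomassé [1] showed that it can always be covered by $\alpha(D)$ cycles, which may intersect.

Jackson [12] obtained a Hamilton cycle under a stronger hypothesis. Let $\alpha_2\ge\alpha(D)$ be the largest size of a set spanning no cycle of length two. He showed that connectivity $2^{\alpha_2}(\alpha_2+2)!$ is sufficient, and Jackson and Ordaz [13] conjectured that $\alpha_2+1$ is. Conditions in terms of $\alpha_2$ say nothing about oriented graphs, where $\alpha_2$ is the number of vertices. The following question about $\alpha(D)$ is discussed in [13], and Kühn and Osthus [15] single it out as a basic open problem.

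**Problem 1.1** (Jackson and Ordaz [13]; Kühn and Osthus [15]). Is there a function $f$ such that every $f(\alpha)$-connected digraph with independence number at most $\alpha$ has a Hamilton cycle?

To our knowledge, the existence of $f$ has remained open. We show that it can be taken to be a polynomial.

**Theorem 1.2.** *There is a constant $C$ such that, for every $\alpha\in\mathbb N$, every $C\alpha^{84}$-connected digraph $D$ with $\alpha(D)\le\alpha$ has a Hamilton cycle.*

The complete bipartite digraph with parts of sizes $\alpha-1$ and $\alpha$ shows that $f(\alpha)\ge\alpha$. We have not optimised the exponent. In particular, we do not decide whether a linear bound holds, nor the conjecture on $\alpha_2$ above.

A related question is whether connectivity forces a digraph to be *$k$-linked*, that is, to contain disjoint paths between any $k$ prescribed pairs of distinct vertices. Thomassen [19] showed that no amount of connectivity makes a general digraph 2-linked. He also proved that sufficiently connected tournaments are $k$-linked [18]. The bound for tournaments was improved by Kühn, Lapinskas, Osthus and Patel [14], and Pokrovskiy [16] made it linear in $k$. Our main result shows that bounded independence number is enough, even if the paths have to cover every vertex.

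**Theorem 1.3.** *There is a constant $C$ such that the following holds for all $\alpha,k\in\mathbb N$. Let $D$ be a $C(\alpha+k)^{84}$-connected digraph with $\alpha(D)\le\alpha$, and let $x_1,\dots,x_k,y_1,\dots,y_k$ be distinct vertices. Then $V(D)$ can be partitioned into $k$ paths, the $\ell$-th of which goes from $x_\ell$ to $y_\ell$.*

Theorem 1.2 is the case $k=1$ of the next statement, after adjusting $C$.

**Corollary 1.4.** *Let $D$ be as in Theorem 1.3 and let $v_1,\dots,v_k$ be distinct vertices. Then*

*(i) $D$ has a Hamilton cycle that visits $v_1,\dots,v_k$ in this order;*

*(ii) $V(D)$ can be partitioned into $k$ cycles, the $\ell$-th of which contains $v_\ell$.*

*Proof.* Choose distinct vertices $x_1,\dots,x_k\notin\{v_1,\dots,v_k\}$ such that each $v_\ell x_\ell$ is an arc. Apply Theorem 1.3 with $y_\ell=v_{\ell+1}$ (indices modulo $k$) for (i), and with $y_\ell=v_\ell$ for (ii). Then add the arcs $v_\ell x_\ell$. ∎

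The rest of the paper proves Theorem 1.3.

## 2 The proof of Theorem 1.3

Our starting point is the method by which Bustamante, Corsten, Frankl, Pokrovskiy and Skokan [3] partitioned edge-coloured hypergraphs of bounded independence number into few monochromatic tight cycles. They set aside an absorber, deal with the vertices that have a dense link to it, and look for the next absorber among the vertices with a sparse link. This can happen only boundedly often, since otherwise the absorbers have a large independent transversal.

We carry out this iteration in a digraph. Our absorbers, called hubs, are constructed in Section 2.3. In Section 2.4 we place polynomially many hubs so that almost every vertex sends many arcs to some hub and receives many arcs from some hub. The exceptional vertices form a few sets, each of which is small compared with the degrees of its members. Two ideas here are adapted from the work of Kühn, Lapinskas, Osthus and Patel on tournaments [14]. One is to build nearly dominating sets from vertices of least degree, and the other is to move the ends of a path cover out of the exceptional sets.

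We must end with exactly $k$ paths, so the hubs also have to be joined to each other. In Section 2.5 we connect them by large bundles of disjoint paths. In Section 2.6 we cover the remaining vertices by few paths and combine all the pieces. The Gallai–Milgram theorem allows us to reduce the number of paths in a bundle without changing its vertex set, so that every hub is entered as often as it is left.

### 2.1 Notation

Digraphs are finite and have no loops or parallel arcs, but may have cycles of length two. Paths and cycles are directed, a single vertex is a path, and *disjoint* means vertex-disjoint. We write $d^+(v)$ for the out-degree of $v$. A vertex $z$ is a *midpoint* of the ordered pair $(x,y)$ if $xz$ and $zy$ are arcs. Logarithms are natural.

In a $\kappa$-connected digraph, all in-degrees and out-degrees are at least $\kappa$. By Menger's theorem, if $Y$ and $X$ are disjoint sets of $q$ vertices in a $q$-connected digraph, then there are $q$ disjoint paths from $Y$ to $X$.

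Fix $a=\max\{\alpha,k\}$. From now on, $D$ denotes a digraph with $\alpha(D)\le a$. We use the constants

$$r=\lceil 48a\log(24a)\rceil,\quad H=2a(r+4),\quad p=4aH^2,\quad b=2Hp,\quad q=256aH^5b,$$

$$s=3q,\quad m=24as,\quad t=600a^2ms,\quad N=22a^2t^2,\quad \kappa=100aHN.$$

Since $H=O(a^2\log(2a))$, we have $\kappa=O(a^{17}H^{33})=O(a^{84})$. It therefore suffices to prove the conclusion of Theorem 1.3 for $\kappa$-connected digraphs.

### 2.2 Covering and rerouting paths

We need three standard facts, and include their short proofs. The first is the inductive form of the Gallai–Milgram theorem (see [2, Chapter 19]).

**Lemma 2.1.** *Let $\mathcal P$ be a collection of more than $a$ disjoint paths in $D$. Their vertices can be partitioned into $|\mathcal P|-1$ paths, each of which starts at the first vertex of a member of $\mathcal P$ and ends at the last vertex of a member of $\mathcal P$. In particular, every subset of $V(D)$ can be partitioned into at most $a$ paths.*

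*Proof.* We use induction on the number of vertices covered. There is an arc $uv$ between the last vertices of two paths. If $v$ is a path on its own, append it to $u$.

Otherwise let $v^-$ be the predecessor of $v$, delete $v$, and apply induction. The resulting paths end at all but one of the current last vertices, which include $u$ and $v^-$. If one of them ends at $v^-$, append $v$ to it. If not, one of them ends at $u$, and we append $v$ there. ∎

The second is the rerouting argument behind Pym's linkage theorem [17]; see also [7].

**Lemma 2.2.** *Let $\mathcal L$ and $\mathcal C$ each be a collection of disjoint paths. We can replace some paths $P\in\mathcal L$ by an initial segment of a path of $\mathcal C$ that meets $P$, followed by a final segment of $P$, so that the resulting $|\mathcal L|$ paths are disjoint and together meet at most $|\mathcal L|$ paths of $\mathcal C$.*

*Proof.* For each $P\in\mathcal L$ we maintain a final segment $P^*$, initially $P$ itself, and at most one partner in $\mathcal C$, initially none. Suppose that some $Q\in\mathcal C$ is not a partner but meets one of the segments. Let $v$ be the first vertex of $Q$ on any segment, say $v\in P^*$. Shorten $P^*$ so that it starts at $v$, and make $Q$ the partner of $P$, releasing any previous partner.

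A previous partner contained the old first vertex of $P^*$ and is disjoint from $Q$. So each step either strictly shortens a segment or gives a partner to a path that had none, and the process stops.

If $P$ now has a partner $Q$, follow $Q$ up to the first vertex of $P^*$ and continue along $P^*$. The earlier vertices of $Q$ lie on no segment, because segments only shrink. Hence the resulting paths are disjoint. Paths of $\mathcal C$ that are not partners meet none of them. ∎

**Lemma 2.3.** *For every $d\ge0$, at most $(2d+1)a$ vertices of $D$ have out-degree at most $d$. In particular, if $D$ has $n\ge12a$ vertices, then at most $n/4$ of them have out-degree at most $n/(12a)$. The same holds for in-degrees.*

*Proof.* The set $U$ of vertices with out-degree at most $d$ spans at most $d|U|$ arcs. By Turán's theorem it contains an independent set of size at least $|U|/(2d+1)$. ∎

### 2.3 Absorbers

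We use a directed version of the crowns of [3], which go back to Erdős, Gyárfás and Pyber [9].

**Definition 2.4.** A *crown* consists of a path $u_0u_1\dots u_t$, its *base*, and $t$ further vertices $w_1,\dots,w_t$, its *rim*, such that $w_i$ is a midpoint of $(u_{i-1},u_i)$ for each $i$.

Any subset of the rim can be inserted into the base without changing the ends of the base. We shall use rim vertices to make connections, and absorb the unused ones at the end.

**Definition 2.5.** A *hub* is a crown with rim $M$, together with disjoint sets $I,O\subseteq M$ of size $m$ such that every pair in $I\times O$ has at least $s$ midpoints in $M$. In each hub we fix sets $X\subseteq I$ and $Y\subseteq O$ of size $q$.

A vertex of $D$ is an *entrance* of the hub if it lies in $X$ or has at least $s$ out-neighbours in $I$. It is an *exit* if it lies in $Y$ or has at least $s$ in-neighbours in $O$.

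Reversing all arcs turns a hub into a hub, with entrances and exits interchanged.

**Observation 2.6.** *Let $v$ be an entrance and $w\ne v$ an exit of a hub with rim $M$. Let $T\subseteq M$ contain $\{v,w\}\cap M$, and suppose that $|T|<s$. Then there is a path from $v$ to $w$ with at most three internal vertices, all in $M\setminus T$.*

Indeed, put $v'=v$ if $v\in X$, and otherwise let $v'$ be an out-neighbour of $v$ in $I\setminus T$. Choose $w'\in O$ symmetrically, and take a midpoint of $(v',w')$ in $M\setminus T$.

**Lemma 2.7.** *Every set of $N$ vertices of $D$ contains a hub.*

*Proof.* We work inside the given set. Let $D'$ be the spanning subdigraph formed by the arcs that have more than $2t$ midpoints. Put $n_1=(4t+1)a$, and consider a set with more than $(2n_1+1)a$ vertices. By Lemma 2.3, it contains a vertex $u$ with more than $n_1$ out-neighbours in the set. By the same lemma, one of these out-neighbours, $w$, has more than $2t$ in-neighbours among them. Thus $uw$ is an arc of $D'$, and so
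$$\alpha(D')\le(2n_1+1)a\le11a^2t.$$
By the Gallai–Milgram theorem, $D'$ has a path with at least $N/(11a^2t)\ge t+1$ vertices. Take $t+1$ consecutive vertices of it as the base, and greedily choose distinct midpoints outside the base. This gives a crown, with rim $M$ say.

We find $I$ and $O$ by dependent random choice (see [10]), working in $D[M]$. Call a pair $(x,y)$ *poor* if $x=y$ or if it has fewer than $s$ midpoints. There are at most $st^2+t^2\le2st^2$ triples $(x,z,y)$ in which $z$ is a midpoint of a poor pair $(x,y)$. By Lemma 2.3, at least $t/2$ vertices have both in-degree and out-degree greater than $t/(12a)=50ams$. One of these, $z$, is a midpoint of at most $4st$ poor pairs.

Let $I$ consist of the $m$ in-neighbours of $z$ that are the first entry of the fewest of these pairs. Together they are the first entry of at most
$$m\cdot\frac{4st}{t/(12a)}=48ams$$
of the pairs. So $z$ has at least $2ams\ge m$ out-neighbours $y$ such that no pair $(x,y)$ with $x\in I$ is poor. Let $O$ consist of $m$ of them. Since every pair $(x,x)$ is poor, $O$ is disjoint from $I$. ∎

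### 2.4 Absorption Lemma

A bounded number of hubs need not have every vertex as an entrance. The following notion describes the exceptions that we can afford.

**Definition 2.8.** A set $Z\subseteq V(D)$ is *out-thin* if each of its vertices has out-degree at least $24a|Z|$ in $D$. *In-thin* sets are defined using in-degrees.

Both properties pass to subsets, and the empty set has both.

**Lemma 2.9.** *For every $K_0\subseteq V(D)$ there are a set $K_1\subseteq V(D)\setminus K_0$ of size at most $HN/2$ and at most $H/2$ disjoint hubs inside $K_1$ with the following property. The vertices outside $K_0\cup K_1$ that are not entrances of any of these hubs can be covered by $a$ out-thin sets.*

*Proof.* Start with $U_1=V(D)\setminus K_0$ and $K_1=\emptyset$. We perform at most $a$ rounds, each of which produces one out-thin set.

In round $j$, if $|U_j|<N$, add $U_j$ to $K_1$ and stop. Otherwise let $C_j$ consist of the $N$ vertices of $U_j$ with the smallest out-degrees in $D$, and let $d_j$ be the largest of these degrees. Add $C_j$ to $K_1$. By Lemma 2.7 there is a hub in $C_j$, and we write $I_j$ for its set $I$.

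Among the vertices of $U_j\setminus C_j$ that are not entrances of this hub, let $L_j$ consist of those with at least $s$ in-neighbours in $I_j$. Let $U_{j+1}$ consist of the others. Then
$$|L_j|\le md_j/s=24ad_j,$$
and every vertex of $L_j$ has out-degree at least $d_j$. Every vertex of $U_{j+1}$ is adjacent, in either direction, to fewer than $2s$ vertices of $I_j$.

To finish the round, we shrink $L=L_j$ by repeating the following operation up to $r$ times. If $|L|<2N$, move all of $L$ to $K_1$ and end the round. Otherwise Lemma 2.3 gives $N$ vertices of $L$ that each have more than $|L|/(12a)$ in-neighbours in $L$. Find a hub among them, and consider its set $I$. There are more than $m|L|/(12a)$ arcs from $L$ to $I$. The vertices with fewer than $s$ out-neighbours in $I$ account for at most $s|L|=m|L|/(24a)$ of these arcs. Hence at least $|L|/(24a)$ vertices of $L$ are entrances of the new hub. Move the $N$ chosen vertices to $K_1$, and remove the entrances from $L$.

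At the end of the round, either $L$ is empty or
$$|L|\le 24ad_j\,e^{-r/(24a)}\le \frac{d_j}{24a}.$$
In both cases $L$ is out-thin.

Suppose that all $a$ rounds are completed and that there is a vertex $v_{a+1}\in U_{a+1}$. For $j=a,\dots,1$ in turn, choose $v_j\in I_j$ adjacent to none of $v_{j+1},\dots,v_{a+1}$. This is possible because those vertices all lie in $U_{j+1}$, so together they exclude fewer than $2as<m$ vertices of $I_j$. We obtain an independent set of size $a+1$, a contradiction.

Thus every vertex outside $K_0\cup K_1$ is an entrance or lies in one of the out-thin sets. The hubs are disjoint by construction, and there are at most $a(r+1)\le H/2$ of them. Finally,
$$|K_1|\le a(r+1)N+2aN+N\le HN/2. \qquad ∎$$

### 2.5 Connecting the hubs

Menger's theorem joins any two hubs by many disjoint paths, but the paths for different pairs of hubs may cross. We overcome this by dividing the vertices into regions $V_i$, where each vertex of $V_i$ can reach an entrance of hub $i$ in a few steps. In the application of the next lemma, $A_i$ is the set of these entrances.

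**Lemma 2.10.** *Let $1\le h\le H$. Let $V_1,\dots,V_h,Y_1,\dots,Y_h$ be disjoint vertex sets in a digraph, and let $A_1,\dots,A_h$ be arbitrary vertex sets. Suppose that the following hold.*

*(a) For all $i\ne j$, there are $q$ disjoint paths from $Y_i$ to $V_j$ in which every vertex except the first lies in $V_1\cup\dots\cup V_h$.*

*(b) If $v\in V_i$ and $T$ is a set of at most $(a+1)q$ vertices with $v\notin T$, then $V_i\setminus T$ contains a path from $v$ to $A_i$ with at most $a+1$ vertices.*

*Then $\bigcup_i(V_i\cup Y_i)$ contains a collection $\mathcal W$ of at most $2Hb$ disjoint paths, each labelled with a type $(i,j)$ such that it starts in $Y_i$ and ends in $A_j$, with the following property. Whenever at most $b/2$ paths are discarded from $\mathcal W$, the pairs that are the type of at least $p$ remaining paths form a strongly connected digraph on $[h]$.*

*Proof.* For $S\subseteq[h]$, write $Y_S=\bigcup_{i\in S}Y_i$ and $U_S=\bigcup_{i\in S}(V_i\cup Y_i)$. Put $q'=q/H=256aH^4b$.

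**Step 1 (Leave each union of regions).** Let $S$ be a non-empty proper subset of $[h]$. Apply (a) to some $i\in S$ and some $j\notin S$, and stop each path at its first vertex outside $U_S$. There is an index $j(S)\notin S$ such that at least $q'$ of the paths stop in $V_{j(S)}$. Using (b), extend $q'$ of them one at a time inside $V_{j(S)}$, avoiding the other last vertices and the earlier extensions.

This gives a family $\mathcal C_S$ of $q'$ disjoint paths. Each consists of a *body*, which starts in $Y_S$ and lies in $U_S$, followed by a *tail*, which lies in $V_{j(S)}$, has at most $a+1$ vertices and ends in $A_{j(S)}$.

We choose the sets $S$ to be used by contracting cycles, as in Edmonds' branching algorithm [8]. Start with the partition of $[h]$ into singletons. While there are at least two parts, draw an arrow from each part $S$ to the part containing $j(S)$. The arrows contain a cycle, and we merge the parts on one such cycle. Let $\mathcal S$ consist of all parts that ever occur, other than $[h]$. Then $|\mathcal S|<2H$, and any two members of $\mathcal S$ are disjoint or nested.

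**Step 2 (Separate the tails).** Consider the paths of all families $\mathcal C_S$ with $S\in\mathcal S$. Say that $P$ *obstructs* $Q$ if they belong to different families and the tail of $P$ meets $Q$. Each path obstructs at most $(a+1)\cdot2H\le4aH$ others, so there are at most $8aH^2q'$ obstructing pairs. Discard the at most $q'/2$ paths that are obstructed by more than $16aH^2$ others.

Now greedily select $2Hb$ paths from each family so that no selected path obstructs another. Each selection rules out at most $1+4aH+16aH^2\le32aH^2$ paths, and we make fewer than $4H^2b$ selections. So fewer than $128aH^4b=q'/2$ paths are ever ruled out, and the selection succeeds. The tail of a selected path now meets no other selected path.

**Step 3 (Separate the bodies).** Process the members of $\mathcal S$ in non-increasing order of size. We maintain a collection $\mathcal L$ of disjoint paths, contained in the union of the selected bodies, with $b$ paths *belonging to* each set processed so far. A path belonging to $S$ starts in $Y_S$, lies in $U_S$, and has the same last vertex as a selected body of $\mathcal C_S$.

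To process $S$, apply Lemma 2.2 to $\mathcal L$ and the $2Hb$ selected bodies of $\mathcal C_S$. If a path belonging to $S'$ is changed, then it met $U_S$, so $S\cap S'\neq\emptyset$. By the order of processing, $S\subseteq S'$. The changed path therefore still starts in $Y_{S'}$ and lies in $U_{S'}$, and its last vertex is unchanged. Since $|\mathcal L|\le(2H-1)b$, at least $b$ selected bodies of $\mathcal C_S$ avoid the rerouted paths. Add $b$ of them to $\mathcal L$ as the paths belonging to $S$.

When all sets have been processed, append the corresponding tail to each path of $\mathcal L$. By Step 2, we obtain a collection $\mathcal W$ of at most $2Hb$ disjoint paths. A path that belongs to $S$ and starts in $Y_i$ receives type $(i,j(S))$.

Suppose that at most $b/2$ paths are discarded. Each $S\in\mathcal S$ keeps at least $b/2=Hp$ paths, so at least $p$ of them have the same type $(i,j(S))$, for some $i\in S$. The digraph in the statement thus has an arc from $S$ to $j(S)$ for every $S\in\mathcal S$. By induction along the merging process, every part induces a strongly connected subdigraph of it. The last part is $[h]$. ∎

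### 2.6 Proof of Theorem 1.3

Let $D$ be $\kappa$-connected, and write $V=V(D)$.

**Step 1 (Place the hubs).** Apply Lemma 2.9 with $K_0=\{x_1,\dots,x_k,y_1,\dots,y_k\}$, obtaining $K_1$. Apply it again to the reverse of $D$, with $K_0\cup K_1$ in place of $K_0$. We obtain $h$ disjoint hubs avoiding $K_0$, where $1\le h\le H$. Let $K$ be the union of $K_0$ and the two sets given by the lemma. Then
$$|K|\le HN+2a\le2HN=\frac{\kappa}{50a}.$$

For hub $i$, denote its rim by $M_i$, its two fixed $q$-sets by $X_i$ and $Y_i$, and its sets of entrances and exits by $A_i$ and $B_i$. Put $A=\bigcup_iA_i$ and $B=\bigcup_iB_i$. We have partitions
$$V\setminus(K\cup A)=E_1\cup\dots\cup E_a,\qquad V\setminus(K\cup B)=F_1\cup\dots\cup F_a,$$
in which every $E_j$ is out-thin and every $F_j$ is in-thin. Some of these sets may be empty. List each partition in non-decreasing order of size. Since $24a|K|\le\kappa$, the set $E_0=K\setminus A$ is also out-thin, and $F_0=K\setminus B$ is in-thin.

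**Step 2 (Connect the hubs).** Let $v\in E_j$ with $j\ge1$. Then $|E_1\cup\dots\cup E_j|\le a|E_j|\le d^+(v)/24$. So $v$ has at least $\kappa/2$ out-neighbours in
$$(A\setminus K)\cup E_{j+1}\cup\dots\cup E_a.$$

Partition $V\setminus K$ into regions $V_1,\dots,V_h$ as follows. First put each vertex of $A\setminus K$ into a region $V_i$ such that it belongs to $A_i$. Then, for $j=a,\dots,1$, put each $v\in E_j$ into a region containing at least $\kappa/(2H)>N$ of the out-neighbours just counted. Following such arcs gives the next property.

$(*)$ *If $v\in V_i$ and $T$ is a set of at most $N$ vertices with $v\notin T$, then $V_i\setminus T$ contains a path from $v$ to $A_i$ with at most $a+1$ vertices.*

By symmetry, for such a set $T$, every vertex outside $K\cup T$ can be reached from $B$ by a path with at most $a+1$ vertices that avoids $K\cup T$.

Extend each $x_\ell$, and the base of each hub, forwards to a vertex of $A$. To do this, step to an unused out-neighbour outside $K$ and apply $(*)$. Similarly, extend each $y_\ell$ and each base backwards to a vertex of $B$. There are at most $4H$ extensions, using at most $8aH\le N/2$ vertices in total, so they can be chosen disjointly. We call the resulting $h+2k$ paths *protected*. Let $K^+$ be the union of $K$ and the protected paths. Then $|K^+|\le3HN<\kappa/30$.

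Apply Lemma 2.10 to the sets $(V_i\setminus K^+)\cup X_i$, $Y_i$ and $A_i$. Condition (a) follows from Menger's theorem, since $D-(K^+\setminus(Y_i\cup X_j))$ is $q$-connected. Condition (b) is trivial for vertices of $X_i\subseteq A_i$. For other vertices it follows from $(*)$, since $(a+1)q+8aH\le N$.

We call the paths of the resulting collection $\mathcal W$ *wires*. They avoid the protected paths and use at most $2q$ vertices of each rim. A wire of type $(i,j)$ starts in $B_i$ and ends in $A_j$.

**Step 3 (Cover the remaining vertices).** Let $R$ be the set of rim vertices that lie on no wire. Let $V^*$ be obtained from $V$ by deleting $R$ and the protected paths, and note that $V\setminus V^*\subseteq K^+$. By Lemma 2.1, we can partition $V^*$ into the wires and at most $a$ further paths, which we call *loose*. We shall modify this partition until every path starts in $B$ and ends in $A$.

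List the sets $E_0,\dots,E_a,F_0,\dots,F_a$ as $Z_1,\dots,Z_{2a+2}$ in non-decreasing order of size, remembering for each whether it is an $E$-set or an $F$-set. We proceed in stages. After stage $j$, there will be at most $a$ loose paths, no path will end in an $E$-set among $Z_1,\dots,Z_j$, and no path will start in an $F$-set among them.

Consider stage $j$, and suppose that $Z_j$ is an $E$-set; the other case is symmetric. Put $Z=Z_1\cup\dots\cup Z_j$. Suppose that a path ends at $v\in Z_j$. This path is loose, because wires end in $A$. Since $Z_j$ is out-thin,
$$|Z|\le(2a+2)|Z_j|\le d^+(v)/6.$$
Hence at most $d^+(v)/2$ vertices of $V^*$ lie in $Z$ or are next to a vertex of $Z$ on their path. Also $|V\setminus V^*|<d^+(v)/2$. So $v$ has an out-neighbour $w\in V^*$ such that neither $w$ nor its neighbours on its path lie in $Z$.

Delete $w$ from its path, which leaves at most two pieces, and append $w$ to the path that now ends at $v$. This is valid also when $v$ and $w$ were on the same path. If $w$ was on a wire, discard that wire and regard its pieces as loose. Now $v$ is no longer a last vertex, and every new first or last vertex lies outside $Z$.

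After at most $a$ such operations, no path ends in $Z_j$. We complete the stage by applying Lemma 2.1 to the loose paths until at most $a$ remain. This creates no new first or last vertices.

After the last stage, $V^*$ is partitioned into at most $2Hb+a$ paths, each starting in $B$ and ending in $A$. We have discarded at most $a(2a+2)\le b/2$ wires.

**Step 4 (Balance and absorb).** The surviving wires keep their types. Give each loose path and each extended base a type $(i,j)$ such that it starts in $B_i$ and ends in $A_j$. Let $n_{ij}$ be the number of paths of type $(i,j)$ in the partition of $V^*$. By Lemma 2.10, the digraph $\Gamma$ on $[h]$ formed by the pairs with $n_{ij}\ge p$ is strongly connected.

Applying Lemma 2.1 to paths of a single type preserves that type. So, independently for each $(i,j)$, we can repartition the vertices of these $n_{ij}$ paths into any prescribed number of paths of type $(i,j)$ between $\min\{a,n_{ij}\}$ and $n_{ij}$.

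Form a list of arcs on $[h]$, with loops allowed, as follows. Take $\min\{a,n_{ij}\}$ copies of each pair $(i,j)$. For each extended base, add one *special* arc given by its type. The list has at most $aH^2+H$ members.

Choose indices $i_\ell$ and $j_\ell$ such that the protected path from $x_\ell$ ends in $A_{i_\ell}$ and the protected path to $y_\ell$ starts in $B_{j_\ell}$. For each $\ell<k$, take a path in $\Gamma$ from $i_\ell$ to $j_\ell$. For $\ell=k$, take a walk from $i_k$ to $j_k$ that traverses the listed arcs one after another, using paths in $\Gamma$ to move between them.

These $k$ walks use at most $k+aH^2+H$ paths of $\Gamma$ altogether. Let $n'_{ij}$ be the number of times they traverse $(i,j)$, not counting special arcs. If $(i,j)\notin\Gamma$, then $n'_{ij}=\min\{a,n_{ij}\}$. If $(i,j)\in\Gamma$, then
$$a\le n'_{ij}\le a+k+aH^2+H\le p\le n_{ij}.$$
We may therefore repartition $V^*$ so that there are exactly $n'_{ij}$ paths of each type $(i,j)$.

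Replace each special arc in the walks by its extended base. Replace each other traversal of an arc by a path of the same type, using every path once. Put the protected path from $x_\ell$ before the $\ell$-th sequence, and the protected path to $y_\ell$ after it. We obtain $k$ sequences of disjoint paths, which together cover exactly $V\setminus R$. For any two consecutive paths, the first ends at an entrance of some hub and the second starts at an exit of the same hub.

There are at most $2Hb+a+H+k\le3Hb$ consecutive pairs. Join them one at a time by Observation 2.6, using at most three new vertices of $R$ for each pair. This is possible because, in any rim $M_i$, the number of vertices that are outside $R$ or already used is at most
$$2q+9Hb<s.$$

We now have $k$ disjoint paths, from $x_\ell$ to $y_\ell$ for each $\ell$, which miss only some vertices of $R$. The base of every hub is a subpath of one of them.Insert each missing rim vertex into its base. The resulting paths partition $V$. ∎
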